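\documentclass[10pt,a4paper]{article}
\usepackage[hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\o{\omega}
\def\tr{\operatorname{tr}}
\def\Op{\operatorname{Op}}
\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\fm{\mathfrak m}
\def\fe{\mathfrak e}
\def\sq{\mathsf q}
\def\sfp{\mathsf p}
\def\les{\lesssim}

\title{From many-body Coulomb dynamics to the Hartree equation:\\ failure of the mean-field approximation for a class of mixed states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ fermions with Coulomb or gravitational interaction in the coupled mean-field and semiclassical regime. We construct mixed quasi-free states with all moments bounded uniformly in $N$ for which the Hartree approximation fails. After a fixed time, which can be taken arbitrarily small, the many-body and the Hartree spatial densities differ by a macroscopic amount. The same is true of the Hartree--Fock approximation. The states are semiclassical up to factors $N^{o(1)}$. The Pauli principle and moment bounds are therefore not enough to justify the mean-field description.
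\end{abstract}

\section{Introduction}

The Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\cK*\varrho_f,\qquad \varrho_f=\int f\,dv,\qquad \cK(x)=\gamma\frac{x}{|x|^3},
\end{equation}
on $\R^3\times\R^3$ describes a plasma if $\gamma=1$ and a self-gravitating gas if $\gamma=-1$. For fermions it is expected to arise from quantum mechanics in two steps. The many-body dynamics is approximated by the Hartree equation, and the Hartree equation by \eqref{VP}. For the second step, the Pauli principle and an energy bound already give convergence of subsequences to weak solutions \cite{LionsPaul}. One would like to know whether such physical bounds also suffice for the first step, so that the regularity assumed in its derivations would be only technical. We show that they do not suffice.
\smallskip

{\it Many-body dynamics.} Since our states are mixed, we work on the fermionic Fock space $\bigoplus_nL^2_a(\R^{3n})$. The Hamiltonian $H_N$ acts on the $n$-particle sector as
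\[
\sum_{j=1}^n\frac{p_j^2}{2}+\frac1N\sum_{i<j}^nV(x_i-x_j),\qquad V(x)=\frac\gamma{|x|},\qquad p=-i\e\nabla,\qquad \e=N^{-1/3}.
\]
A trace class operator $\o$ on $L^2(\R^3)$ is called fermionic if $0\le\o\le1$. It determines a unique gauge-invariant quasi-free state $\Gamma_\o$ with one-particle density matrix $\o$. Given $\o_N$ with $\tr\o_N=N$, we denote by $\Gamma^{(1)}_{N,t}$ the one-particle density matrix of $e^{-itH_N/\e}\,\Gamma_{\o_N}\,e^{itH_N/\e}$.
\smallskip

{\it Fermionic mean-field regime.} In this scaling $\Gamma^{(1)}_{N,t}$ should be close, for times of order one, to the solution with datum $\o_N$ of
\begin{equation}\label{HF}
i\e\partial_t\o_{N,t}=\Big[\frac{p^2}2+V*\varrho_{\o_{N,t}}-\iota X_{\o_{N,t}}\,,\,\o_{N,t}\Big].
\end{equation}
Here $\varrho_\o(x)=N^{-1}\o(x;x)$ and $X_\o(x;y)=N^{-1}V(x-y)\o(x;y)$. This is the Hartree equation if $\iota=0$ and the Hartree--Fock equation if $\iota=1$. Both are globally well posed for data of finite energy \cite{BDF}.
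\smallskip

{\it State of the art.} For smooth interactions, the Vlasov equation was derived from the dynamics of fermions in \cite{NS,Spohn}. The approximation \eqref{HF} was proved in trace norm in \cite{BPS} for Slater determinants and in \cite{BJPSS} for mixed quasi-free states. These two works assume a semiclassical structure, that is, bounds of the type $\tr|[x,\o_N]|\le CN\e$. The Coulomb case was treated in \cite{PRSS} under commutator bounds assumed at all positive times. For regular mixed states, \cite{CLS} covers the potentials $|x|^{-a}$ with $a<1/2$, and the Coulomb potential on a small time scale or with a cutoff. The step from \eqref{HF} to \eqref{VP} was obtained in trace norm in \cite{BPSS} for regular interactions. For the Coulomb potential it was obtained conditionally by Saffirio \cite{Saf}, and for general smooth data by Lafleche and Saffirio \cite{LS}.

On the classical side, velocity moments are propagated by \eqref{VP} \cite{LP}. Uniqueness holds if the density is bounded or only mildly unbounded \cite{Loeper,Miot,CISS}. Non-uniqueness has recently been proved for the forced equation in one dimension \cite{Iac} and for the three-dimensional system \cite{NU}. Instabilities are known to spoil the classical mean-field limit at times of order $\log N$ \cite{HN}. We know of no earlier counterexample to \eqref{HF} on a bounded time interval.
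\smallskip

{\it Notation and main result.} We quantize a function $g$ on phase space by
\[
\Op(g)(x;y)=N\int g\Big(\frac{x+y}2,v\Big)e^{iv\cdot(x-y)/\e}\,dv .
\]
Thus $\Op(g)=(2\pi)^3g^w$, where $g^w$ is the semiclassical Weyl operator, and $\varrho_{\Op(g)}=\varrho_g$. The Wigner transform $W_N$ of $\o_N$ is defined by $\o_N=\Op(W_N)$. The symbol $\Xi$ stands for any quantity bounded by
\[
\exp\big(C\sqrt{\log N}\big)=N^{o(1)}.
\]
The constant $C$ may change from line to line and may depend on the number of derivatives or weights involved.

\begin{theorem}\label{main}
Let $\gamma=\pm1$ and $\iota\in\{0,1\}$. There are $T>0$, $c>0$ and, for all large $N$, fermionic operators $\o_N$ with $\tr\o_N=N$ that have the following properties.
\begin{itemize}
\item[i)] $W_N$ is bounded in $L^\infty$ uniformly in $N$, and for every $j\in\mathbb N$
\[
\sup_N\iint(1+|x|+|v|)^j\,|W_N|\,dx\,dv<\infty .
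\]
\item[ii)] Every Schwartz seminorm of $W_N$ is at most $\Xi$. For $t\in[0,T]$ and $\xi,y\in\R^3$, the solution of \eqref{HF} satisfies
\[
\tr\big|[e^{i(\xi\cdot x+y\cdot p)},\o_{N,t}]\big|\le N\e\,\Xi\,(1+|\xi|+|y|).
\]
\item[iii)] There are functions $\varphi_N$ on $\R^3$ with $\|\varphi_N\|_\infty+\|\nabla\varphi_N\|_\infty\le1$ such that
\begin{equation}\label{fail}
\big|\tr\varphi_N(x)\big(\Gamma^{(1)}_{N,T}-\o_{N,T}\big)\big|\ge cN .
\end{equation}
\end{itemize}
The time $T$ can be chosen arbitrarily small.
\end{theorem}

\noindent Some comments are in order.
\begin{itemize}
\item By \eqref{fail}, $\tr|\Gamma^{(1)}_{N,T}-\o_{N,T}|\ge cN$. The failure is stronger than this, since it is visible in the spatial density and in the weak topology. The initial state is exactly quasi-free and the interaction has no cutoff.

\item Property i) gives the Lions--Perthame moment condition, assumption i) of \cite{Saf}, at every order. In particular the energy per particle is bounded. Property ii) is the usual semiclassical structure with the constant replaced by $N^{o(1)}$, and it holds on all of $[0,T]$. Consequently, no bound $\tr|\Gamma^{(1)}_{N,T}-\o_{N,T}|\le A\,N^{1-\delta}$ can hold with $A$ polynomial in the weighted Sobolev norms of $W_N$.

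\item The theorem is not a consequence of non-uniqueness for \eqref{VP}, and we use no result of \cite{NU}. Non-uniqueness transfers to \eqref{HF} the amplification of perturbations that vanish sufficiently slowly as $\e\to0$. The many-body dynamics can follow such perturbations. Here we must amplify a perturbation smaller than $N^{-1/2}=\e^{3/2}$, far below the scale $\e$.

\item The theorem does not cover Slater determinants, and it does not identify the many-body state at time $T$. It is consistent with the validity of \eqref{HF} for data that are smooth uniformly in $N$.
\end{itemize}

{\it Strategy.} We find two quasi-free states whose distance in the trace norm of Fock space tends to zero, but whose Hartree evolutions are macroscopically different at time $T$. The many-body evolution is unitary, so it cannot follow both. This conflict between linear and nonlinear dynamics has been used to limit the validity of bosonic mean-field equations \cite{CY}. The work lies in producing the separation in bounded time, under the Pauli principle and with bounded moments.

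The amplification is carried out by a chain of about $\sqrt{\log N}$ classical devices. Each consists of a \emph{lens} of fast particles, with very small mass, and a \emph{probe} of slow particles. The lens drives the probe through iterates of a standard map with a large parameter. The probe is placed only on orbits that amplify a displacement with one common sign. Its dipole field then displaces the next probe by much more than its own initial displacement. The ingredients come from alternating-gradient focusing \cite{CS}, the anti-integrable limit of the standard map \cite{AA}, plasma echoes \cite{GOM} and Lorenz's cascade of errors \cite{Lorenz}.

Each particle is stirred by at most one device. The classical solution therefore stays smooth up to factors $\Xi$, although the total gain is a power of $N$. This allows us to show that \eqref{HF} acts as the Vlasov--Poisson system with an additional force of size at most $\e^{1.8}$. A perturbation of size about $\e^{1.6}$ dominates this force a priori, and the many-body state cannot detect it.
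\smallskip

{\it Plan of the paper.} Section \ref{aux} states the classical amplification result and proves two quantum estimates. Section \ref{proof} deduces Theorem \ref{main}. Section \ref{states} constructs the classical states.

\section{Auxiliary Lemmas and Propositions}\label{aux}

Let $J$ be a large absolute constant. We use the following standard bounds \cite[Chapters 7 and 9]{DS}. If $g$ is supported in a ball of radius $\Xi$ and $\|g\|_{C^{J-5}}\le\Xi$, then
\begin{equation}\label{weyl}
\tr|\Op(g)|\le N\Xi,\qquad \|\langle p\rangle^4\Op(g)\|\le\Xi,\qquad |\hat g(\xi,y)|\le\Xi\,(1+|\xi|+|y|)^{-8}.
\end{equation}
We have $[x,\Op(f)]=i\e\Op(\nabla_vf)$ and $[p,\Op(f)]=-i\e\Op(\nabla_xf)$. If $f$ has such a support and $\|f\|_{C^J}\le\Xi$, it follows that
\begin{equation}\label{comm}
\tr\big|[e^{i(\xi\cdot x+y\cdot p)},\Op(f)]\big|\le N\e\,\Xi\,(|\xi|+|y|).
\end{equation}

The first proposition is purely classical. It is proved in Section \ref{states}.

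\begin{proposition}\label{amp}
There are $T\in(0,1)$, which can be chosen arbitrarily small, and $c_0>0$ such that the following holds for all large $N$.

{\rm(a)} There is a probability density $f^{\rm in}=\int a_\alpha^2\,d\alpha$ all of whose moments are bounded uniformly in $N$. The index $\alpha$ runs over a space of measure at most $\Xi$ with a distinguished atom $\alpha_0$ of measure one. The $a_\alpha$ are real, are supported in the ball of radius $\Xi$, and satisfy $\|a_\alpha\|_{C^j}\le\Xi$ for each $j$. For $|\sigma|\le\e^{1.55}$, let $f^{\rm in}_\sigma$ be obtained by replacing $a_{\alpha_0}$ with $a_{\alpha_0}(x-\sigma e_1,v)$. Then $f^{\rm in}_\sigma\le\frac12(2\pi)^{-3}$.

{\rm(b)} There is $\varphi$ with $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1$ that has the following property. For each $|\sigma|\le\e^{1.55}$, let $f_\sigma$ solve \eqref{VP} on $[0,T]$ with datum $f^{\rm in}_\sigma$ and with $E$ replaced by $E+F_\sigma$. Assume that $\sup_t\|F_\sigma(t)\|_{C^J}\le\e^{1.8}$ and that the characteristics depend continuously on $\sigma$. Then there are values $\sigma_+,\sigma_-$ such that
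\[
\Big|\int\varphi\,(\varrho_{f_{\sigma_+}}-\varrho_{f_{\sigma_-}})(T)\,dx\Big|\ge c_0 .
\]
Moreover, on $[0,T]$ the functions $f_{\sigma_\pm}$ are supported in the ball of radius $\Xi$ and satisfy $\|f_{\sigma_\pm}\|_{C^J}\le\Xi$.
\end{proposition}

Next we compare \eqref{HF} with a forced classical solution. Put $r_N=\e^{1/(20J)}$. Fix $\theta\in C_c^\infty(\R^3)$ equal to one near the origin, and split
\[
V=V^<+V^>,\qquad V^<(x)=\theta(x/r_N)V(x).
\]
We compare at the level of operators, as in \cite{BPSS,Saf}, and decompose $V^<$ into scales, in the spirit of \cite{PRSS,Saf,LS}. The long-range part of the error is put into the classical equation. This removes the exponential factor from the Gr\"onwall estimate.

\begin{proposition}\label{semi}
Let $\o_t$ solve \eqref{HF} on $[0,t']$, where $t'\le1$. Let $f$ solve \eqref{VP} with the additional force
\begin{equation}\label{force}
F=-\nabla V^>*(\varrho_\o-\varrho_f).
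\end{equation}
Assume that $f$ is supported in the ball of radius $\Xi$ and that $\|f\|_{C^J}\le\Xi$. Set $\fe(t)=N^{-1}\tr|\o_t-\Op(f(t))|$. If $\fe(0)\le\e^2\Xi$ and $\fe\le\e^{1.9}$ on $[0,t']$, then $\fe\le\e^2\Xi$ on $[0,t']$.
\end{proposition}

\begin{proof}
Let $U=V*\varrho_f+V^>*(\varrho_\o-\varrho_f)$ be the potential acting on $f$. Then
\[
i\e\partial_t\Op(f)=\Big[\frac{p^2}2+U,\Op(f)\Big]-B,
\]
where $B$ has the kernel
\[
B(x;y)=\Big(U(x)-U(y)-\nabla U\big(\tfrac{x+y}2\big)\cdot(x-y)\Big)\Op(f)(x;y).
\]
Duhamel's formula with the unitary propagator of \eqref{HF} gives
\begin{equation}\label{duh}
\fe(t)\le\fe(0)+\frac1{N\e}\int_0^t\Big(\tr|B|+\tr\big|[V^<*(\varrho_\o-\varrho_f),\Op(f)]\big|+\tr\big|[X_\o,\Op(f)]\big|\Big)ds .
\end{equation}
We use throughout that $\|\varrho_\o-\varrho_f\|_1\le\fe$.

{\it The term $B$.} The bracket in its kernel equals
\[
\frac12\int_{-1/2}^{1/2}\big(\tfrac12-|u|\big)^2\,\nabla^3U\big(\tfrac{x+y}2+u(x-y)\big)\cdot(x-y)^{\otimes3}\,du .
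\]
Expand $\nabla^3U$ in plane waves. Each wave acts by unitary multiplications on the left and on the right. Hence
\[
\tr|B|\le C\e^3\,\|\widehat{\nabla^3U}\|_1\,\tr|\Op(\nabla_v^3f)|\le N\e^3\Xi,
\]
because $\|\widehat{\nabla^3U}\|_1\le\Xi+Cr_N^{-4}\fe\le\Xi$.

{\it The short-range term.} Write $V^<=\sum_rV_r$, where $r=2^{-i}r_N$, $i\ge0$, and $V_r=r^{-1}\chi(\cdot/r)$ for a fixed $\chi\in C^\infty_c$. Let $\chi_r$ be a smooth bump at scale $r$ equal to one on the support of $V_r$. The estimates below are invariant under translation of $V_r$. By the Birman--Solomyak bound \cite[Theorem 4.5]{Simon},
\[
\tr|g(x)\langle p\rangle^{-4}|\le C\e^{-3/2}\sum_Q\|g\|_{L^2(Q)},
\]
where the cubes $Q$ have side $\e$ and tile $\R^3$. For $r<\e$, this and \eqref{weyl} give $\tr|[V_r,\Op(f)]|\le r^{-1}(r/\e)^{3/2}\Xi$. For $r\ge\e$ we write
\[
[V_r,\Op(f)]=V_r[\chi_r,\Op(f)]+[V_r,\Op(f)]\chi_r .
\]
In the two commutators on the right, expand $\chi_r$ and $V_r$ in plane waves and use
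\[
[e^{i\xi\cdot x},\Op(f)]=-\e\int_0^1e^{iu\xi\cdot x}\Op(\xi\cdot\nabla_vf)\,e^{i(1-u)\xi\cdot x}\,du .
\]
The remaining factor $V_r$ or $\chi_r$ commutes with the plane waves. We obtain $\tr|[V_r,\Op(f)]|\le\e r^{-2}(r/\e)^3\Xi=N\e r\,\Xi$. Summing over $r$, the short-range term is at most $N\e\,r_N\Xi\,\fe$.

{\it The exchange term.} Write $\Op(f)$ as the superposition of the operators $e^{i(\xi\cdot x+y\cdot p)}$ with a weight proportional to $\hat f$. Then $X_{\Op(f)}$ is the same superposition with the additional factor $\gamma\e^2/|y|$. By \eqref{weyl} and \eqref{comm},
\[
\tr|[X_{\Op(f)},\Op(f)]|\le N\e^3\Xi .
\]
For a unit vector $u$, the Fourier representation of $V$ gives
\[
\tr\big|\langle p\rangle^{-2}X_{|u\rangle\langle u|}\big|\le\frac CN\int\big\|\langle p\rangle^{-2}e^{i\xi\cdot x}u\big\|_2\,\frac{d\xi}{|\xi|^2}\le\frac C{N\e}.
\]
For $|\xi|>1/\e$ we used the Cauchy--Schwarz inequality and $\int\|\langle p\rangle^{-2}e^{i\xi\cdot x}u\|_2^2\,d\xi=C\e^{-3}$. The spectral decomposition of $\o-\Op(f)$ now yields
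\[
\tr|[X_{\o-\Op(f)},\Op(f)]|\le\e^{-1}\Xi\,\fe=N\e^2\Xi\,\fe .
\]

Altogether $\fe(t)\le\e^2\Xi+r_N\Xi\int_0^t\fe$. Since $r_N\Xi\to0$, the claim follows.
\end{proof}

The last lemma is a form of the Powers--St\o rmer estimate \cite{PS}.

\begin{lemma}\label{qf}
Let $S,S'$ be Hilbert--Schmidt operators from $L^2(\R^3)$ to a Hilbert space $\mathfrak k$, with $\|S\|^2,\|S'\|^2\le2/3$. Then
\[
\tr|\Gamma_{S^*S}-\Gamma_{S'^*S'}|\le C\|S-S'\|_{\rm HS}.
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $\mathfrak k$ is finite-dimensional. The map $Y=(S^*,\sqrt{1-SS^*})$ is an isometry from $\mathfrak k$ into $L^2(\R^3)\oplus\mathfrak k$. Let $\Psi$ be the Slater determinant of its range. The restriction of $\Psi$ to the Fock space over $L^2(\R^3)$ is $\Gamma_{S^*S}$. Define $Y'$ and $\Psi'$ in the same way. Then
\[
|\langle\Psi,\Psi'\rangle|^2=\det(Y^*Y'Y'^*Y)\ge1-\|(1-Y'Y'^*)Y\|_{\rm HS}^2\ge1-\|Y-Y'\|^2_{\rm HS}.
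\]
The power series of the square root gives $\|Y-Y'\|_{\rm HS}\le C\|S-S'\|_{\rm HS}$. Restriction does not increase the trace distance, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $a_{\alpha,\sigma}$ be the functions of Proposition \ref{amp}(a) after the shift by $\sigma$. Define
\[
S_\sigma u=\big((2\pi)^{3/2}a^w_{\alpha,\sigma}u\big)_\alpha,\qquad \o_\sigma=S_\sigma^*S_\sigma=(2\pi)^3\int(a^w_{\alpha,\sigma})^2\,d\alpha .
\]
Then $\o_\sigma\ge0$ and $\tr\o_\sigma=N$. The first-order term in the Weyl product of a symbol with itself vanishes. Therefore
\[
\o_\sigma=\Op(f^{\rm in}_\sigma+\e^2g_\sigma),
\]
where every Schwartz seminorm of $g_\sigma$ is at most $\Xi$. By the sharp G\aa rding inequality, $\o_\sigma\le\frac12+\e\Xi\le\frac23$. Thus $\o_\sigma$ is fermionic, satisfies i) and the first part of ii), and obeys $\tr|\o_\sigma-\Op(f^{\rm in}_\sigma)|\le N\e^2\Xi$.

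Let $\o_{\sigma,t}$ solve \eqref{HF} with datum $\o_\sigma$. For fixed $N$ it is continuous in $\sigma$ in trace norm. Let $f_\sigma$ solve \eqref{VP} with datum $f_\sigma^{\rm in}$ and with the additional force
\[
F_\sigma=\frac{F}{\max(1,\e^{-1.8}\|F\|_{C^J})},\qquad F=-\nabla V^>*(\varrho_{\o_{\sigma,t}}-\varrho_{f_\sigma}).
\]
For fixed $N$ this force is smooth in $x$ and is a Lipschitz function of the characteristics. The usual iteration for compactly supported data therefore gives a unique solution, whose characteristics are continuous in $\sigma$. It exists on $[0,T]$ because velocities stay bounded; see Section \ref{pert}.

Take $\sigma_\pm$ from Proposition \ref{amp}(b), and define $\fe$ for each of the two values as in Proposition \ref{semi}. As long as $\fe\le\e^{1.9}$ we have
\[
\|F\|_{C^J}\le Cr_N^{-J-2}\fe\le\e^{1.8},
\]
so that $F_{\sigma_\pm}=F$. Proposition \ref{semi} and a continuity argument give $\fe\le\e^2\Xi$ on $[0,T]$. With \eqref{comm} this proves the second part of ii) for both $\o_{\sigma_+}$ and $\o_{\sigma_-}$. It also gives
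\begin{equation}\label{sep}
\big|\tr\varphi\,(\o_{\sigma_+,T}-\o_{\sigma_-,T})\big|\ge N(c_0-\e^2\Xi).
\end{equation}

The operators $S_{\sigma_+}$ and $S_{\sigma_-}$ differ only in the component $\alpha_0$. Hence
\[
\|S_{\sigma_+}-S_{\sigma_-}\|_{\rm HS}^2=N\|a_{\alpha_0,\sigma_+}-a_{\alpha_0,\sigma_-}\|_2^2\le N\e^{3.1}\Xi=\e^{0.1}\Xi\longrightarrow0 .
\]
Let $\Gamma_\pm$ be the many-body evolutions of $\Gamma_{\o_{\sigma_\pm}}$ at time $T$. By Lemma \ref{qf} and unitarity, $\tr|\Gamma_+-\Gamma_-|\to0$. Both states commute with the number operator $\mathcal N$ and satisfy $\tr\mathcal N^2\Gamma_\pm\le N^2+N$. The Cauchy--Schwarz inequality over the sectors gives
\[
\big|\tr\varphi\,(\Gamma_+^{(1)}-\Gamma_-^{(1)})\big|\le CN\big(\tr|\Gamma_+-\Gamma_-|\big)^{1/2}=o(N).
\]
Comparing with \eqref{sep}, we see that \eqref{fail} holds with $c=c_0/3$ for at least one of $\o_{\sigma_+}$ and $\o_{\sigma_-}$. We take that operator as $\o_N$. \qed

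\section{Amplifying states of the Vlasov--Poisson system}\label{states}

This section proves Proposition \ref{amp}. The devices are indexed by levels $n$ with
\[
n_0\le n\le k:=\big\lfloor(0.32\log(1/\e))^{1/2}\big\rfloor,
\]
where $n_0$ is a large constant. The constants in $\les$ and $O(\cdot)$ are independent of $n$, $k$ and $n_0$. The symbol $o(1)$ tends to zero as $n_0\to\infty$, uniformly in $n$ and $k$. We write $x=(x_1,x_\perp)$.

The parameters of level $n$ are
\[
h=e^{-n},\quad d=h^3,\quad \ell=h^4,\quad K=e^{n^{2/3}},\quad \lambda=K^{12},\quad R=\lambda^2,\quad r=K^{25}\ell,\quad m=\lfloor33n^{1/3}\rfloor .
\]
We add an index when another level is meant. Fixed powers of $K$ are $h^{-o(1)}$. Fixed powers of $n$, as well as $C^m$, are $K^{o(1)}$. Moreover $K^m=h^{-33+o(1)}$.

Choose $\Theta$ so that $(\Theta-\frac\pi2)/\sqrt2\in\frac\pi2+\pi\mathbb N$ and $M:=\cosh(\Theta-\frac\pi2)\in[K^{10},CK^{10}]$. Put $t_n=n^{-3}$ for $n<k$ and $t_k=0$, and set
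\[
I_n=[t_n,t_n+m\Theta/\lambda],\qquad T=t_{n_0},\qquad T_*=t_{n_0-1}.
\]
We call $[t_n,t_{n-1}]$ the \emph{stage} $n$. Its length lies between $cn^{-4}$ and $Cn^{-3}$, whereas $|I_n|\le K^{-11}$. Higher levels act earlier.

We use the following elementary bounds, which also underlie \cite{Loeper,Miot}. For $0<\eta<1/2$ let $\kappa_\eta(x)=\max(|x|,\eta)^{-3}$ and $\cK_\eta(x)=\gamma x\kappa_\eta(x)$. Then
\begin{equation}\label{kern}
\begin{gathered}
|\cK_\eta(x)-\cK_\eta(x')|\les|x-x'|\,(\kappa_\eta(x)+\kappa_\eta(x')),\qquad \|\cK-\cK_\eta\|_1\les\eta,\\
\kappa_\eta*\varrho\les\|\varrho\|_\infty\log(1/\eta)+\|\varrho\|_1,\qquad \|\cK*\varrho\|_\infty\les\|\varrho\|_1^{1/3}\|\varrho\|_\infty^{2/3}.
\end{gathered}
\end{equation}

\subsection{Fields of straight streams}

For $v=|v|\vartheta$ with $|\vartheta_1|\le1/2$, let $e(\vartheta)=e_1\times\vartheta/|e_1\times\vartheta|$ and write
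\[
y=qe_1+\zeta_1e(\vartheta)+\zeta_2\vartheta .
\]
Fix a nonzero function $g_0(\zeta_1,\zeta_2,|v|,\vartheta_1)$ that is the square of a smooth function. We take it supported in $1\le\zeta_1\le2$, $|\zeta_2|\le1$, $1\le|v|\le2$, $|\vartheta_1|\le1/2$. For $\beta(q)\ge0$ define
\[
g_\beta(y,v)=\beta(q)\,g_0,\qquad Z_\beta(x)=\int_\R du\iint g_\beta(y,v)\,\cK(x-y-uv)\,dy\,dv .
\]
This is the field of a family of charged lines, each at distance at least one from the axis $\R e_1$. Let
\[
D=\operatorname{diag}(1,-\tfrac12,-\tfrac12),\qquad \cC=\{|x_1|\le30K,\ |x_\perp|\le1/4\}.
\]

\begin{lemma}\label{lines}
There are even functions $\beta_{\pm1},\beta_*$, each the square of a smooth function, with the following properties.

{\rm(a)} $\beta_{\pm1}$ are independent of $n$ and supported in $[-4,4]$. For $|x|\le1/2$ we have $Z_{\beta_{\pm1}}=\pm Dx+O(|x|^2)$ and $\nabla Z_{\beta_{\pm1}}=\pm D+O(|x|)$.

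{\rm(b)} $\beta_*$ is supported in $[-2K^2,2K^2]$, and its smooth square root has derivatives bounded uniformly in $n$. On $\cC$ the field $Z:=Z_{\beta_*}$ satisfies $|Z|\les\log K$ and $|\nabla Z|+|\nabla^2Z|\les1$. Its first component satisfies
\[
Z_1=\sin2\pi x_1+O(K^{-1}+|x_\perp|),\qquad \nabla Z_1=2\pi\cos(2\pi x_1)\,e_1+O(K^{-1}+|x_\perp|).
\]
\end{lemma}

\begin{proof}
The field $Z_\beta$ is axisymmetric, and it is the gradient of a harmonic function in $|x_\perp|<1$. The formula for the field of a line gives
\[
(Z_\beta)_1(x_1e_1)=\gamma\int d\mu_0(c)\int\beta(q)\,\frac{x_1-q}{(x_1-q)^2+c^2}\,dq ,
\]
where $\mu_0$ is a fixed positive measure in the variable $c=\zeta_1(1-\vartheta_1^2)^{-1/2}\in[1,3]$.

For even $\beta$, symmetry and harmonicity give $Z_\beta(0)=0$ and show that $\nabla Z_\beta(0)$ is a multiple of $D$. The multiple is
\[
\gamma\iint\beta(q)\frac{c^2-q^2}{(c^2+q^2)^2}\,dq\,d\mu_0 .
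\]
It has opposite signs for bumps supported in $|q|\le1/2$ and in $3\le|q|\le4$. Normalizing these bumps proves (a).

For (b) take $\beta_*=c_*(1+\gamma\cos2\pi q)\chi(q/K^2)^2$. Here $\chi$ is even and smooth, equals one on $[-1,1]$, and is supported in $[-2,2]$. Note that $1\pm\cos2\pi q$ is a smooth square. We have
\[
\int_\R\cos(2\pi q)\frac{x_1-q}{(x_1-q)^2+c^2}\,dq=\pi e^{-2\pi c}\sin2\pi x_1 .
\]
For $|x_1|\le30K$, the cutoff and the even non-oscillating part of $\beta_*$ contribute $O(K^{-1})$ in $C^1$. Choose $c_*$ so that the amplitude of the sine is one. The remaining bounds follow by integrating in $q$, since the $j$-th derivative of the field of a line is $O((1+|x_1-q|)^{-1-j})$ on $\cC$.
\end{proof}

\subsection{The kicked oscillator}

Let $a(u)$ and $b(u)$ be $\Theta$-periodic, with $a=-1$ on $[0,\frac\pi2)$, $a=1$ on $[\frac\pi2,\Theta)$, and $b=\mathbf 1_{[0,K/M]}$ on $[0,\Theta)$. We call $C_j=[j\Theta,(j+1)\Theta]$ the $j$-th cycle. For a curve $y(u)$ put
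\[
q_j=y_1(j\Theta),\qquad p_j=My_1'(j\Theta)-\sqrt{M^2-1}\,q_j .
\]

Let $\psi_0,\psi_1$ solve $\psi''=a\psi$ on $C_0$ with $\psi_0(0)=0$, $\psi_0'(0)=1$, $\psi_1(\Theta)=0$ and $\psi_1'(\Theta)=-1$. Explicitly,
\[
\psi_0=\sin u,\quad \psi_1=M\cos u+\sqrt{M^2-1}\,\sin u\qquad\text{on }[0,\tfrac\pi2],
\]
\[
\psi_0=\cosh(u-\tfrac\pi2),\quad \psi_1=\sinh(\Theta-u)\qquad\text{on }[\tfrac\pi2,\Theta].
\]
Their Wronskian is $M$, and $|\psi_i|+|\psi_i'|\le2M$. We translate them to each cycle. If $y''=aDy+g$, variation of constants gives
\begin{equation}\label{lin}
\begin{gathered}
q_{j+1}=p_j+\int_{C_j}\psi_1g_1,\qquad p_{j+1}=-q_j+\int_{C_j}\psi_0g_1,\\
|y_1|+|y_1'|\le2(|q_j|+|p_j|)+8M\int_{j\Theta}^u|g_1|\qquad\text{for }u\in C_j .
\end{gathered}
\end{equation}
In the variables $(y_\perp,\sqrt2y_\perp')$, the transverse monodromy is a quarter rotation times a fixed symmetric matrix. It has trace zero, so its square is $-1$. The transverse propagator between any two times is therefore bounded by an absolute constant.

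\begin{lemma}\label{osc}
Let $y$ take values in $\cC$ and solve
\[
y''=aDy+bZ(y)+e
\]
on an initial segment of $[0,m\Theta]$. Assume that $\int_{C_j}|e|\le K^{-20}$ for all $j$ and that $|y_\perp(0)|+|y_\perp'(0)|\le2K^{-9}$.

{\rm(a)} We have $|y_\perp|+|y'_\perp|\le K^{-8}$. If $|q_j|,|p_j|\le K+1$, then $|y|+|y'|\le13K$ on $C_j$, and
\begin{equation}\label{std}
q_{j+1}=p_j+K\sin2\pi q_j+O(1),\qquad p_{j+1}=-q_j+O(1).
\end{equation}

{\rm(b)} Let $\tilde y$ be a second curve in $\cC$. Suppose that on $C_j$ both curves have transverse part $O(K^{-8})$ and velocity $O(K)$, and that $q_j,\tilde q_j$ lie within $1/6$ of the same integer. Suppose that $w=\tilde y-y$ solves
\[
w''=aDw+b\,(Z(\tilde y)-Z(y))+\tilde e,\qquad \int_{C_j}|\tilde e|\les K^{-20}\sup_{C_j}|w|+\epsilon/M .
\]
Let $(\sq_j,\sfp_j)$ be the coordinates $(q_j,p_j)$ of $w$. Put $z_j=(|w_\perp|+|w_\perp'|)(j\Theta)$ and $\|w\|_j=|\sq_j|+|\sfp_j|+z_j$. Then
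\[
\sup_{C_j}(|w|+|w'|)\les K\|w\|_j+\epsilon ,
\]
and for some $c_j\in[3,7]$,
\begin{equation}\label{cone}
\begin{gathered}
\sq_{j+1}=\sfp_j+c_jK\sq_j+O(K^{-1}\|w\|_j+\epsilon),\\
|\sfp_{j+1}|+z_{j+1}\les|\sq_j|+z_j+K^{-1}\|w\|_j+\epsilon .
\end{gathered}
\end{equation}
The bounds on $C_j$ also hold on an incomplete last cycle.
\end{lemma}

\begin{proof}
(a) The total transverse forcing is at most $Cm(K^{-9}\log K+K^{-20})$, which gives the first bound. Hence $|Z_1(y)|\le1+o(1)$. Since $M\int_{C_j}b=K$, the bound on $|y|+|y'|$ follows from \eqref{lin}. During the kick, that is, on the support of $b$, we have
\[
\psi_1=M(1+O(K^{-9})),\qquad \psi_0=O(K^{-9}),\qquad y_1=q_j+O(K^{-8}).
\]
Then \eqref{lin} gives \eqref{std}.

(b) Let $A=\sup_{C_j}(|w|+|w'|)$. During the kick, $w=w(j\Theta)+O(K^{-9}A)$. The linear estimates give
\[
A\les K\|w\|_j+K^{-8}A+\epsilon ,
\]
which is the first claim. During the kick, Lemma \ref{lines} also gives $Z_1(\tilde y)-Z_1(y)=c(u)w_1+O(K^{-1}|w_\perp|)$ with $c(u)\in[3,7]$. By axisymmetry $\nabla_\perp Z_1$ vanishes on the axis, so the last error is in fact $O(K^{-8}|w_\perp|)$. Inserting this into \eqref{lin} and using the transverse bound proves \eqref{cone}.
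\end{proof}

\subsection{The reference solution}

We describe the solution by labelled trajectories $X(t,z)$ with $\ddot X=E(t,X)$, together with a measure $\nu$ on the labels $z$. Let $E_n$ be the field of level $n$. The \emph{centre} $\xi_n$ of this level solves
\[
\ddot\xi_n=(E-E_n)(t,\xi_n),\qquad \xi_n(0)=d_ne_1,\qquad \dot\xi_n(0)=0 .
\]
We use the sets
\begin{align*}
\cZ_n^\theta(t)&=\xi_n(t)+\theta\big(\ell\,\cC+B(0,h^{7/2}\operatorname{dist}(t,I_n))\big),\qquad \cZ_n=\cZ_n^1,\\
\cA_n(t)&=\xi_n(t)+\{x:\ |x|\ge d/2,\ |x_\perp|\le|x|/10\}.
\end{align*}
There are three kinds of particles.
\smallskip

{\it Lens $n$.} The labels are $(s,y,v)$ with $s\in I_n$. The trajectory is fixed by $X(s)=\xi_n(s)+y$ and $\dot X(s)=\dot\xi_n(s)+v$. With $u=\lambda(s-t_n)$, the measure is $G(s,y,v)\,ds\,dy\,dv$, where
\[
G=\frac1{Rr}\,g_{\beta_{a(u)}}\Big(\frac yr,\frac vR\Big)+\frac{b(u)}{R\ell}\,g_{\beta_*}\Big(\frac y\ell,\frac vR\Big).
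\]
We say that the two terms have scale $r'=r$ and $r'=\ell$. On the support of $G$ we have $|y|\les r$. The mass flux $\iint G\,dy\,dv$ is $O(R^2r^2)=h^{8-o(1)}$.
\smallskip

{\it Probe $\cP_n$.} Write $X(t)=\xi_n(t)+\ell\,y(\lambda(t-t_n))$. At time $t_n$ the probe has the phase space density
\begin{equation}\label{probe}
h^8\,\chi_0(q_0,p_0,y_\perp(0),y_\perp'(0))^2\,\prod_{j=1}^m\chi_1(q_j)^2\ \chi_* .
\end{equation}
The three cutoffs take values in $[0,1]$ and are chosen as follows.
\begin{itemize}
\item $\chi_0$ is a smooth bump equal to one on $\{|q_0|\le\frac18,\ |p_0|\le K,\ |y_\perp|+|y_\perp'|\le K^{-9}\}$. It is supported in the same set with the bounds $\frac17$, $K+1$ and $2K^{-9}$.
\item $\chi_1$ is smooth. It equals one within $\frac18$ of the integers $i$ with $|i|\le K/8$, and it is supported within $\frac17$ of these integers.
\item $\chi_*$ is a continuous function of the trajectory $X-\xi_n$. It equals one if $X(t)\in\cZ^{1/2}_n(t)$ for all $t\le T_*$, and it vanishes unless $X(t)\in\cZ_n(t)$ for all $t\le T_*$.
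\end{itemize}
We write $\fm_n=\nu(\cP_n)$. Then $\fm_n\le h^{32-o(1)}$.
\smallskip

{\it Background.} Fix a probability density $f_b\le\frac14(2\pi)^{-3}$ that is the square of a smooth function with compact support in $\{|x|\ge3\}$. At time zero the background is the multiple of $f_b$ that makes the total mass equal to one.
\smallskip

These prescriptions depend on $E$, so we need a fixed point. Consider families of nonnegative spatial densities on $[0,T_*]$, one for the background and one for each level, with the following properties. The background has mass at most one and density at most $C$. Level $n$ has mass at most $h^7$ and density at most $CR$. All densities are supported in a fixed large ball, and all are uniformly Lipschitz in time as functionals on Lipschitz functions. These families form a convex set that is compact for weak convergence, uniform in time.

By \eqref{kern}, their fields are log-Lipschitz, with $\|E_n\|_\infty\le h^2$ and $\|E\|_\infty\les1$. Trajectories are thus well defined, and velocities change by $o(1)$ on $[0,T_*]$. The particles of lens $n$ satisfy
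\begin{equation}\label{straight}
X(t)-\xi_n(t)=y+(t-s)v+O\big((t-s)^2\big),\qquad \dot X(t)=v+O(1).
\end{equation}
The phase space density of the lens is the integral of $G$ along trajectories. The transverse speed is at least $R/2$ in a fixed direction. A trajectory therefore spends a time $O(r'/R)$ in the support of the term of scale $r'$, and the phase space density is $O(R^{-2})$. Hence the spatial density of the lens is $O(R)$. That of the probe is $O(h^8)$, and that of the background is bounded in terms of $f_b$.

With suitable constants, the prescriptions therefore map the convex set into itself. The map is continuous, because the trajectories depend continuously on the densities by Osgood's lemma. The Schauder--Tychonoff theorem gives a solution $f$ of \eqref{VP} on $[0,T_*]$, which we fix from now on.

We will also consider perturbed lenses that have the same bound on the phase space density and satisfy \eqref{straight} with an additional error $O(\ell^2)$. Part (a) of the next lemma applies to them as well.

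\begin{lemma}\label{lens}
In this lemma, $X$ and $d\nu$ refer to lens $n$.

{\rm(a)} The spatial density of the lens is $\les R^{-1}+R\min(1,r^2|x-\xi_n|^{-2})$. Outside the stages $n$ and $n+1$ we have $|X-\xi_n|\ge10$. For $x\in\cA_n(t)$,
\begin{equation}\label{axial}
|x-X|\gtrsim d+R|t-s|,\qquad \int\frac{d\nu}{|x-X|^2}\le h^4,\qquad \int\frac{d\nu}{|x-X|^3}\le h .
\end{equation}
For $x\in\cZ_n(t)$,
\begin{equation}\label{inner}
|x-X|\gtrsim r'+R|t-s|,\qquad \int\frac{d\nu}{|x-X|^3}\les R,\qquad \int_{t\notin I_n}\sup_{x\in\cZ_n(t)}\int\frac{d\nu}{|x-X|^3}\,dt\le h^3 .
\end{equation}

{\rm(b)} In $\cZ_n(t)$, with $x'=x-\xi_n(t)$ and $u=\lambda(t-t_n)$, the field of the lens is
\[
\mathbf 1_{I_n}(t)\,R\,\big(rZ_{\beta_{a(u)}}(x'/r)+b(u)\,\ell Z(x'/\ell)\big)+e_2 .
\]
The error satisfies $\int\sup_x|e_2|\,dt\le h^7$ and $\int\sup_x|\nabla e_2|\,dt\le h^3$.
\end{lemma}

\begin{proof}
(a) By \eqref{straight}, $\dot X$ makes an angle $O(R^{-1}+r/|X-\xi_n|)$ with $\pm(X-\xi_n)$. The phase space density is $O(R^{-2})$ and the speed is $O(R)$, so the density bound follows. Outside the stages $n$ and $n+1$ we have $|t-s|\gtrsim n^{-4}$, and $Rn^{-4}$ is large.

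The velocity $v$ makes an angle of at least $\pi/3$ with the axis, and $|y|\ll d$. This gives the first bound in \eqref{axial}. The straight line $y+(t-s)v$ has distance at least $\max(r',(r'+R|t-s|)/4)$ from the axis. Since $\operatorname{dist}(t,I_n)\le|t-s|$, this gives the first bound in \eqref{inner}.

The integral bounds follow by integrating in $s$ and using the mass flux $O(R^2r^2)$. For the second bound in \eqref{inner} and the term of scale $\ell$, one first integrates along the axis in $q$. This avoids a loss of $K^2$.

(b) Let $i\in\{0,1\}$ be the number of derivatives. Replacing the trajectories by straight lines costs at most
\[
CR^2r^2\int_{-1}^1u^2(\ell+R|u|)^{-3-i}\,du\le h^{8-4i-o(1)} .
\]
Next replace $G(s)$ by $G(t)$ and integrate over all $s\in\R$. By scaling, this produces the stated main term. The function $G$ has $O(m)$ jumps in time. Hence the set of $t$ with $G(t-u)\ne G(t)$ has measure $O(\min(1,m|u|))$. The error integrated in time is at most
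\[
CR^2r^2\int_\R\min(1,m|u|)\,(\ell+R|u|)^{-2-i}\,du\le h^{8-4i-o(1)} .\qedhere
\]
\end{proof}

\begin{lemma}\label{geom}
On $[0,T_*]$ we have $\xi_n-\xi_{n+1}=(d_n-d_{n+1})(e_1+o(1))$, and $\cZ_n\subset\cA_j$ for $j\ne n$. In \eqref{probe}, $\chi_*=1$ wherever the other factors do not vanish. In particular $\cP_n$ stays in $\cZ_n^{1/2}$. Finally, $\fm_n=h^{32+o(1)}$.
\end{lemma}

\begin{proof}
{\it Centres.} For $n_0$ large, the centres stay in $|x|\le1/2$ and the background stays in $|x|\ge2$. Because of $\chi_*$, the probe $\cP_j$ lies in $\cZ_j$. Together with \eqref{axial}, this gives
\[
|E_j|\les h_j^4,\qquad |\nabla E_j|\les h_j\qquad\text{on }\cA_j .
\]
Suppose that up to some time $|\xi_n-\xi_{n+1}-(d_n-d_{n+1})e_1|\le d_n/100$ for all $n$. Then $\cZ_n\subset\cA_j$ for $j\ne n$, and the segment $[\xi_n,\xi_{n+1}]$ lies in $\cA_j$ for $j\notin\{n,n+1\}$. Therefore $|\ddot\xi_n-\ddot\xi_{n+1}|\les d_n$. This improves the assumed bound to $CT_*^2d_n$ and proves the first two claims. It also shows that $|\nabla(E-E_n)|\les1$ on $\cZ_n$.

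{\it The equation for the probe.} The field of $\cP_n$ is at most $h^{15}$, by \eqref{kern}. Consider a trajectory that lies in $\cZ_n$ during $I_n$. By Lemmas \ref{lines} and \ref{lens}, its rescaled curve satisfies
\[
y''=aDy+bZ(y)+e(u,y),\qquad \int_{C_j}\sup_y|e|\le K^{-20}.
\]
Indeed, the other levels and the background contribute $O(K/R)$ to $e$. The nonlinear part of $Z_{\beta_{\pm1}}$ contributes $O(K^2\ell/r)$. Both are $O(K^{-23})$, and $\Theta=K^{o(1)}$. The remaining contributions are, after integration, bounded by positive powers of $h$. The same estimates, with \eqref{kern} for the field of $\cP_n$, give
\begin{equation}\label{lip}
|e(u,y)-e(u,\tilde y)|\le\varpi(u)|y-\tilde y|+e^{-2n^2},\qquad \int_{C_j}\varpi\le K^{-20}.
\end{equation}

Suppose that the smooth factors in \eqref{probe} do not vanish. By Lemma \ref{osc}(a) and induction on the cycles, $|y|+|y'|\le13K$ and $|y_\perp|\le K^{-8}$ throughout $I_n$. Outside $I_n$, and as long as $X\in\cZ_n$, the time integral of $|\ddot X-\ddot\xi_n|$ is $O(T_*h^{7/2}+h^7)$. The relative velocity thus stays below $h^{7/2}/2$. Hence $X\in\cZ_n^{1/2}$ at all times, and $\chi_*=1$.

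{\it Mass of the probe.} Fix $q_0$ and the transverse data in the set where $\chi_0=1$, and let $p_0$ vary in $[-K,K]$. By \eqref{std}, $q_1$ then sweeps $[-K/4,K/4]$. Suppose that on some interval of $p_0$ each of $q_1,\dots,q_j$ stays within $\frac18$ of a prescribed integer of modulus at most $K/8$. Suppose also that $q_j$ sweeps the whole corresponding interval of length $\frac14$. Then $q_{j+1}$ sweeps $[-K/2,K/2]$, again by \eqref{std}.

By induction we find at least $(K/5)^m$ disjoint intervals of $p_0$ on which $\prod_j\chi_1(q_j)=1$. On each of them $q_m$ varies by $\frac14$. For two points of one interval, Lemma \ref{osc}(b) and \eqref{lip} give
\[
\|w\|_m\le(CK)^m\big(|\tilde p_0-p_0|+e^{-n^2}\big).
\]
Each interval therefore has length at least $(CK)^{-m}/8$, and their union has measure at least $C^{-m}$. Returning to the original variables gives $\fm_n\ge h^8\ell^6h^{o(1)}$.
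\end{proof}

\subsection{Transfer of a perturbation}\label{pert}

Shift $\cP_k$ by $\sigma e_1$ at time $t_k=0$. Let $\tilde X$ be the trajectories of the resulting solution with an additional force $F$, where $\|F\|_\infty\le\e^{1.8}$. The phase space bounds of each group of particles are preserved. A continuity argument with \eqref{kern} shows, as before, that the field is $O(1)$ and that velocities change by $o(1)$.

Put $\delta X=\tilde X-X$. In stage $n$ define
\[
U(t,z)=\sup_{t_n\le s\le t}\big(|\delta X|+|\delta\dot X|\big)(s,z),\qquad \Delta=\sup_zU,\qquad \delta_j=\sup_{\cP_j}U,
\]
\[
\cD=\max\Big(\sup_{\text{lenses, background}}U,\ \max_{j<n}h_j^7\delta_j\Big),\qquad W=\sum_{j>n}\int_{\cP_j}U\,d\nu .
\]
Let $\sigma_n$ be the mean of $\delta X_1(t_n)$ over $\cP_n$. We call it \emph{admissible} if
\[
e^{-5.1n^2}\le|\sigma_n|\le e^{-4.9n^2}.
\]
Property $(H_n)$ consists of two requirements. First, $\Delta\le\ell_j^2$ throughout each earlier stage $j>n$. Second, at time $t_n$,
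\begin{equation}\label{Hn}
\begin{gathered}
|\delta X-\sigma_ne_1|+\lambda^{-1}|\delta\dot X|\le|\sigma_n|/10\quad\text{on }\cP_n,\\
\cD\le h^{1/2}|\sigma_n|,\qquad W\le Kd^3|\sigma_n|,\qquad \Delta\le h^{-30}|\sigma_n| .
\end{gathered}
\end{equation}
Clearly $(H_k)$ holds, with $\sigma_k=\sigma$.

\begin{proposition}\label{transfer}
Let $n>n_0$. If $(H_n)$ holds and $\sigma_n$ is admissible, then $(H_{n-1})$ holds and
\[
\sigma_{n-1}=-\gamma\,\sigma_n\,e^{10n+o(n)} .
\]
\end{proposition}

\begin{proof}
We work in stage $n$, on the largest time interval on which $\Delta\le\ell^2$. Step 3 shows that this interval is the whole stage.

On this interval the perturbed probes $j\le n$ lie in $\cZ_j$, and the perturbed probes $j>n$ lie in $\cA_i$ for all $i\le n$. Every perturbed lens $j$ satisfies \eqref{straight} up to an error $O(\ell_j^2)$. For $j\le n$ this follows from $\Delta\le\ell^2$. For $j>n$ it follows from the bound on $\Delta$ at the time $s\in I_j$ and the boundedness of the field. Thus Lemma \ref{lens}(a) holds for both solutions.

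\smallskip
{\it Step 1: the coupling.} Let $\eta=e^{-5.5n^2}$. The choice of $k$ gives $\|F\|_\infty\le\eta$. By \eqref{kern},
\begin{equation}\label{pair}
|\delta\ddot X(z)|\les\int\kappa(z,z')\big(|\delta X(z)|+|\delta X(z')|\big)\,d\nu(z')+R\eta ,
\end{equation}
where $\kappa(z,z')=\kappa_\eta(X(z)-X(z'))+\kappa_\eta(\tilde X(z)-\tilde X(z'))$. Note that $R\eta\le h^{100}|\sigma_n|$.

Put $\mu(t,z)=\int\kappa(z,z')\,d\nu(z')$. The probe $\cP_j$ contributes $O(h_j^8n^2+\fm_j)$ to $\mu$. The background and the lenses $j\notin\{n-1,n\}$ have bounded total density, so they contribute $O(n^2)$. A lens $j\in\{n-1,n\}$ contributes at most
\[
Cn^2\big(1+R_j\min(1,r_j^2|X-\xi_j|^{-2})\big),
\]
plus the same expression with $\tilde X$.

If $z$ belongs to any lens, it moves past $\xi_j$ with speed at least one in a fixed direction. The time integral of the minimum is then $O(r_j)$. If $z$ belongs to the background or to a probe other than $\cP_j$, the minimum is $O(r_j^2/d_j^2)$. For $z\in\cP_j$ we use \eqref{inner} instead. Since the stage has length $O(n^{-3})$, we conclude that
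\begin{equation}\label{mu}
\int\mu(t,z)\,dt\les1/n\qquad\text{for }z\notin\cP_n .
\end{equation}
For $z\in\cP_n$ the same holds after the contribution of lens $n$ during $I_n$ is removed. That contribution is $O(R)$.

\smallskip
{\it Step 2: the particles outside $\cP_n$.} We integrate \eqref{pair} in time. By \eqref{mu}, the terms containing $\delta X(z)$ can be absorbed into the left-hand side.

Consider the terms containing $\delta X(z')$. The lenses, the background and the probes $j<n$ together contribute $O(\cD/n)$ for each $z\notin\cP_n$. For these probes we use $h_j^8n^2\delta_j\le h_jn^2\cD$.

Now let $z'$ belong to a probe $j\ge n$. If $z$ is in a lens or in the background, Lemma \ref{lens}(a) gives $\int\kappa(z,z')\,dt\les\ell^{-2}$. If $z\in\cP_i$ with $i<n$, then $h_i^7\kappa(z,z')\les h_i^7d_i^{-3}\le\ell^{-2}$. Hence
\[
\cD\les\cD(t_n)+\ell^{-2}(W+\fm_n\delta_n)+R\eta .
\]

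Next integrate \eqref{pair} over the probes $j>n$. Their total mass is at most $h^{31}$, and their distance from $\cP_n$ is at least $cd$. For their mutual interaction we use the symmetry of $\kappa$ and \eqref{mu}. This gives
\[
W\les W(t_n)+h^{31}\cD+h^{31}d^{-3}\fm_n\delta_n+R\eta .
\]
Finally, \eqref{pair} and \eqref{mu} give $\Delta\les\Delta(t_n)+\delta_n+R\eta$. Combining these bounds with \eqref{Hn}, we obtain
\begin{equation}\label{passive}
\cD\les h^{1/2}|\sigma_n|+\ell^{-2}\fm_n\delta_n,\qquad d^{-3}W\les K|\sigma_n|+h^{13}\fm_n\delta_n,\qquad \Delta\les h^{-30}|\sigma_n|+\delta_n .
\end{equation}

\smallskip
{\it Step 3: amplification in $\cP_n$.} Let $z\in\cP_n$. Split the force difference due to lens $n$ into two parts. The first is the reference field evaluated at $\tilde X$ minus the same field at $X$, and is described by Lemma \ref{lens}(b). The second is the change of the field itself, which is $O(R\cD)$ by \eqref{inner}. All other sources are estimated by \eqref{pair}. By \eqref{passive}, the terms not proportional to $\delta X(z)$ are bounded by
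\begin{equation}\label{forcing}
C\big(R\cD+d^{-3}W+h^8n^2\delta_n+R\eta\big)\les K|\sigma_n|+h^7\delta_n .
\end{equation}

Let $w=\delta X/\ell$ as a function of $u$, and put $b_0=M|\sigma_n|/\ell$. Then Lemma \ref{osc}(b) applies on each cycle $C_j$ with
\[
\epsilon=b_0/K+h^6\sup_{\cP_n}\,\sup_{u\le(j+1)\Theta}(|w|+|w'|).
\]
By \eqref{Hn}, $\|w\|_0\les b_0$. Induction on $j$, taking suprema over $\cP_n$, gives $\|w\|_j\le(CK)^{j+1}b_0$. Since $C^m=K^{o(1)}$, it follows that
\[
\epsilon\le b_0/K+h^5K^jb_0 .
\]

Property \eqref{Hn} also shows that $-\operatorname{sgn}(\sigma_n)\sfp_0\in[0.7b_0,1.3b_0]$ and $|\sq_0|+z_0\les b_0/M$. By \eqref{cone}, $\sq_1=\sfp_0(1+o(1))$ and $|\sfp_1|+z_1=o(b_0)$. For $j\ge1$, induction in \eqref{cone} then gives
\[
\sq_{j+1}/\sq_j\in[2K,8K],\qquad |\sfp_{j+1}|+z_{j+1}\les|\sq_j| .
\]
Here we used that $|\sq_j|\ge K^{j-1}b_0/2$, so that $\epsilon\les|\sq_j|/K$.

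Thus $\sq_m$ has the sign of $-\sigma_n$ for every particle of the probe. Set $v_z=\ell\lambda|\sq_m|$. Then $v_z=h^{-33+o(1)}|\sigma_n|$, and the ratio of any two of the $v_z$ is at most $C^m$. During $I_n$ we have $|\delta X|\les v_z/\lambda$. At the end $t^+$ of $I_n$ we have $\delta\dot X=-\operatorname{sgn}(\sigma_n)v_z(e_1+o(1))$.

After $t^+$ we use Step 1 and \eqref{forcing}. They bound $\int|\delta\ddot X|\,dt$ by $o(1)\sup|\delta X|+CK|\sigma_n|+Ch^7\delta_n$. Therefore $\delta_n\les\sup_zv_z$, and throughout the stage
\begin{equation}\label{dipole}
\delta X=-\operatorname{sgn}(\sigma_n)\,v_z\big((t-t^+)_+(e_1+o(1))+O(\lambda^{-1})\big)\qquad\text{on }\cP_n .
\end{equation}
The upper bounds above also hold if the time interval ends inside a cycle. With \eqref{passive} they give $\Delta\le h^{-34}|\sigma_n|$, which is much smaller than $\ell^2$. The interval is therefore the whole stage.

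\smallskip
{\it Step 4: reception by $\cP_{n-1}$.} Put
\[
\cW=\int_{\cP_n}v_z\,d\nu=h^{-1+o(1)}|\sigma_n|,\qquad d'=d_{n-1}-d_n,\qquad \tau=t_{n-1}-t^+\gtrsim n^{-4}.
\]
Then $\fm_n\delta_n\le C^m\cW$. Since $d^3/\ell^2=h$, the bounds \eqref{passive} give
\begin{equation}\label{small}
\cD+d^{-3}W\le h^{0.9}d^{-3}\cW .
\end{equation}

For both solutions, the vector from a particle of $\cP_n$ to a particle of $\cP_{n-1}$ is $d'(e_1+o(1))$. Moreover $\nabla\cK(d'e_1)=\gamma d'^{-3}\operatorname{diag}(-2,1,1)$. Hence \eqref{dipole} gives, on $\cP_{n-1}$,
\[
\delta\ddot X=-2\gamma\operatorname{sgn}(\sigma_n)\,\frac{\cW}{d'^3}\,(t-t^+)_+(e_1+o(1))+g .
\]
By \eqref{pair}, \eqref{mu} and \eqref{small}, the remainder satisfies
\[
\int|g|\,dt\les\frac1n\sup|\delta X|+(\lambda^{-1}+h^{0.9})\frac{\cW}{d^3}.
\]
At time $t_n$ the differences on $\cP_{n-1}$ are $O(h^{-7}|\sigma_n|)$, which is negligible compared with $\tau^3\cW/d^3=h^{-10+o(1)}|\sigma_n|$. Integrating twice, we obtain at time $t_{n-1}$
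\[
\delta X=-\gamma\operatorname{sgn}(\sigma_n)\,\frac{\cW\tau^3}{3d'^3}\,(e_1+o(1)),\qquad |\delta\dot X|\les\frac{\cW\tau^2}{d^3}.
\]
This proves the formula for $\sigma_{n-1}$ and the first line of \eqref{Hn} at level $n-1$.

It also shows that $d^{-3}\cW\les n^{12}|\sigma_{n-1}|$. The new value of $\cD$ is controlled by \eqref{small}. The new value of $W$, which now includes $\cP_n$, is $O(\cW)$. Finally $\Delta\le h^{-34}|\sigma_n|\le h^{-25}|\sigma_{n-1}|$. These bounds give the second line of \eqref{Hn} at level $n-1$.
\end{proof}

\subsection{Regularity}

\begin{lemma}\label{reg}
The reference solution satisfies $\|f\|_{C^j}\le\Xi$ for every $j$. The flow has derivatives of each order bounded by $\Xi$ along the particle trajectories. If $(H_{n_0})$ holds and $\|F\|_{C^J}\le1$, then the perturbed solution has $C^J$ norm at most $\Xi$ on $[0,T]$.
\end{lemma}

\begin{proof}
We treat the reference solution first. By Lemma \ref{geom} we may drop $\chi_*$ from \eqref{probe}. Then $f$ is expressed through smooth functions of the flow, whose derivatives of each order are at most $e^{Ck}$. The flow is H\"older continuous because $E$ is log-Lipschitz. Schauder estimates and iteration show that $f$ is smooth in $(x,v)$. It remains to obtain quantitative bounds.

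Let $Y_j=1+\sup_t\|\nabla^j\varrho_f\|_\infty$ and $\Lambda=k^2+\log Y_1$. With $\eta=e^{-\Lambda}$,
\[
\nabla E=\nabla\cK_\eta*\varrho_f+(\cK-\cK_\eta)*\nabla\varrho_f ,
\]
so $|\nabla E|\les\kappa_\eta*\varrho_f+1$. Repeat Step 1 of the last proof with $n^2$ replaced by $\Lambda$, and sum over the stages. Along each particle trajectory we find
\[
|\nabla E(t,X(t))|\les\Lambda\,\varpi(t),\qquad \int_0^{T_*}\varpi\les1 .
\]
There is one exception: for particles of $\cP_n$ one must add $O(\lambda_n^2)$ during $I_n$.

Estimate a solution $w$ of the variational equation $\ddot w=(\nabla E)w$ in the norm $\sqrt\Lambda|w|+|\dot w|$. On the exceptional interval use the weight $\lambda_n+\sqrt\Lambda$ instead of $\sqrt\Lambda$. Since $\lambda_n|I_n|=m\Theta\les n$, the first derivative of the flow between any two times is at most $\exp(C\sqrt\Lambda+Ck)$. The supports lie in a ball of radius $CR_k$, so $Y_1\le\exp(C\sqrt\Lambda+Ck)$. This forces $\Lambda\les k^2$. As $k\les\sqrt{\log N}$, the first derivatives of $f$, of $E$ and of the flow are at most $\Xi$.

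Suppose that the bounds hold up to order $j-1$, and put $A_j=1+\sup_t\|\nabla^jE\|_\infty$. The $j$-th derivative of the flow solves the variational equation with a source. This source is linear in $\nabla^jE$ and otherwise involves only lower derivatives. The $j$-th derivatives of the flow and of $f$, and hence $Y_j$, are therefore at most $\Xi A_j$. Splitting $\cK$ as above gives, for any small $\eta$,
\[
A_j\le\Xi\,Y_{j-1}\log(1/\eta)+C\eta Y_j\le\Xi\log(1/\eta)+\eta\,\Xi A_j .
\]
We choose $\eta$ so that the last term is $A_j/2$. This gives $A_j\le\Xi$.

The perturbed solution has data whose derivatives are bounded by $\Xi$. Under $(H_{n_0})$, the bounds of Step 1 hold for it in all the stages that cover $[0,T]$. The same argument applies to it up to order $J$, with $E+F$ in place of $E$.
\end{proof}

\subsection{Proof of Proposition \ref{amp}}

Let $f^{\rm in}=f(0)$. It is a superposition of squares of smooth functions. There is one for the background, one for each probe, and one for each $s\in I_n$ and each of the two terms of $G$. Let $\alpha_0$ correspond to $\cP_k$. The bounds on the $a_\alpha$ follow from Lemma \ref{reg}. For $n_0$ large,
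\[
f^{\rm in}_\sigma\le\tfrac14(2\pi)^{-3}+C\sum_n(R_n^{-2}+h_n^8)\le\tfrac12(2\pi)^{-3}.
\]
Level $n$ has mass at most $e^{-7n}$ and is supported in $|x|+|v|\le Ce^{24n^{2/3}}$. All moments are therefore bounded uniformly in $N$. This proves (a).

For (b), fix a sign, and let $\sigma$ run over the admissible values of $\sigma_k$ with that sign. These satisfy $|\sigma|\le e^{-4.9k^2}\le\e^{1.55}$ for large $N$. Each $\sigma_n$ is a continuous function of $\sigma$.

Suppose that on a closed interval of values of $\sigma$, property $(H_n)$ holds, $\sigma_n$ is admissible, and $|\sigma_n|$ attains both ends of the admissible range. Proposition \ref{transfer} applies on this interval. For $n\ge n_0$,
\[
5.1n^2-10n+o(n)>5.1(n-1)^2,\qquad 4.9n^2-10n+o(n)<4.9(n-1)^2 .
\]
Hence $|\sigma_{n-1}|$ crosses its whole admissible range. There is thus a closed subinterval with the same properties at level $n-1$.

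By induction we find $\sigma_+>0>\sigma_-$ for which $(H_{n_0})$ holds and $\sigma_{n_0}$ is admissible. By Proposition \ref{transfer}, the two resulting values of $\sigma_{n_0}$ have opposite signs. Lemma \ref{reg} gives the regularity of $f_{\sigma_\pm}$.

Finally, choose $\varphi$ supported in $\cZ_{n_0}(T)$ and equal to $c'(x-\xi_{n_0}(T))_1$ on $\cZ_{n_0}^{3/4}(T)$. The constant $c'>0$ depends only on $n_0$ and is chosen so that $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\le1$. For the reference solution and for both perturbed solutions, $\cP_{n_0}$ lies in $\cZ^{3/4}_{n_0}(T)$, and no other particle lies in $\cZ_{n_0}(T)$. Therefore
\[
\int\varphi\,(\varrho_{f_{\sigma_\pm}}-\varrho_f)(T)\,dx=c'\,\fm_{n_0}\,\sigma_{n_0},
\]
and the claim holds with $c_0=2c'e^{-33n_0-5.1n_0^2}$. The time $T=n_0^{-3}$ can be made arbitrarily small. \qed

\end{document}
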